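\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,array}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PGSO}{PGSO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Spin}{Spin}
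\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Algebraic classes of local systems on $\CA_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the algebraic classes in the cohomology of every local system
$\VV_\lambda$ of regular highest weight on the moduli space $\CA_4$ of
principally polarized abelian fourfolds. They are spanned by Shimura
subvarieties of type $\Sp_4\times\SL_2(F)$, their rank is a Hodge number of a
local system on $\CA_3$, and they occur in exactly the Hecke eigenspaces
predicted by the Tate conjecture. The proof uses triality.
\end{abstract}

\maketitle

\section{Introduction}

Let $p:\CX\to\CA_g$ be the universal principally polarized abelian variety of
dimension $g$. The irreducible representation $V_\lambda$ of $\Sp_{2g}$ of
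highest weight $\lambda$, applied to $R^1p_*\Q$, gives a local system
$\VV_\lambda$. The weight is \emph{regular} if $\lambda_1>\dots>\lambda_g>0$.
The cohomology $H^*(\CA_g,\VV_\lambda)$ is a direct summand of the cohomology of
the fibre power $\CX^{|\lambda|}$, cut out by an algebraic correspondence. Let
$\Alg_\lambda$ be the subspace of classes of algebraic cycles. We determine
$\Alg_\lambda$ for $g=4$ and all regular $\lambda$.

Getzler \cite{Getzler} computed the Euler characteristics of these local systems
on $\CM_2\subset\CA_2$. Motivic refinements were conjectured in genus $2$ and
$3$ in \cite{FvdG,BFG}. At the level of Galois representations they were proved
by Petersen \cite{Petersen} and Ta\"ibi \cite{Taibi}, and Ta\"ibi describes the
intersection cohomology in every genus. Some of the summands which appear are
powers of the cyclotomic character, and the Tate conjecture asks for cycles to
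account for them. For regular weights this problem first arises in genus $3$.
There Gross and Savin \cite{GS} proposed Hilbert modular threefolds, and Cauchi,
Lemma and Rodrigues Jacinto \cite{CLR} confirmed cases of their conjecture
assuming that a certain archimedean integral is non-zero. We know of no earlier
result for regular weights in genus $4$.

Here are the cycles. Write $W=\Q^8$ as an orthogonal sum $W'\oplus W''$ of
symplectic spaces of dimension $4$. Let $F$ be a real quadratic field or
$\Q\times\Q$, acting faithfully on $W''$ by self-adjoint endomorphisms, and put
$$
H=\Sp(W')\times\SL_F(W'')\cong\Sp_4\times\SL_2(F).
$$
We call such a subgroup $H$ of $\Sp_8$ \emph{special}. Its connected Shimura
variety $Z_H$ has dimension $5$ and is finite over $\CA_4$. It parametrizes
abelian fourfolds isogenous to a product of two surfaces, one of which has
multiplication by $F$. By the first fundamental theorem of invariant theory, an
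invariant $\xi\in V_\lambda^H$ is a polynomial in divisor classes on
$\CX^{|\lambda|}|_{Z_H}$. Its Gysin image $[Z_H,\xi]\in
H^{10}(\CA_4,\VV_\lambda)$ is therefore algebraic.

We write $H_!$ for the image of compactly supported cohomology in ordinary
cohomology.

\begin{theorem}\label{main}
Let $\lambda$ be a regular weight of $\Sp_8$.
\begin{enumerate}
\item If $\lambda_1+\lambda_4\ne\lambda_2+\lambda_3$, then $\Alg_\lambda=0$.
\item If $\lambda_1+\lambda_4=\lambda_2+\lambda_3$, then $\Alg_\lambda$ is
spanned by the classes $[Z_H,\xi]$, and
$$
\dim\Alg_\lambda=h^{\mu_1+3,\,\mu_2+\mu_3+3}\bigl(H^6_!(\CA_3,\VV_\mu)\bigr),
\qquad \mu=(\lambda_2+\lambda_3+2,\ \lambda_1-\lambda_3,\ \lambda_1-\lambda_2).
$$
\item A Hecke eigenspace in $H^{10}_!(\CA_4,\VV_\lambda)\otimes\C$ meets
$\Alg_\lambda\otimes\C$ non-trivially if and only if each of its $\ell$-adic
realizations contains a non-zero Tate class.
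\end{enumerate}
\end{theorem}

For example, by Arthur's multiplicity formula, each Siegel cusp eigenform of
genus $3$ and weight $\mu+(4,4,4)$ with cuspidal transfer to $\GL_7$ contributes
$1$ to $\dim\Alg_\lambda$. Part (3) is weaker than the full Tate conjecture: it
uses all realizations at once, and it does not exclude a second Tate class in an
eigenspace which contains an algebraic one.

A model for the proof is the case of divisors in genus $2$; compare
\cite{Weissauer}. The isomorphism $\Sp_4\cong\Spin_5$ turns the period of a cusp
form over a Humbert surface into a Fourier coefficient of its theta lift, a
modular form of half-integral weight. If the lift is non-zero, then so is one of
the periods. In genus $4$ we use triality instead, in the chain
$$
\Sp_8\xrightarrow{\ \text{theta}\ }\Or_8
\xrightarrow{\ \text{triality}\ }\Or_8
\xrightarrow{\ \text{theta}\ }\Sp_6 .
$$
The combination of theta lifts with triality is due to Chenevier and Lannes
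\cite{CL}, and was developed by Chenevier and Gan \cite{CG}. We show that this
chain turns periods over $H$ into the Fourier coefficients of type $(4,2)$ on
$\Sp_6$ which are used in \cite{GG,PoSh,CLR}.

Two difficulties remain. A non-zero period might vanish on the vector which
defines a cohomology class; we rule this out in Sections 2 and 3. And a cusp
form on $\Sp_6$ might have no coefficient of type $(4,2)$; in Section 4 we rule
this out for the relevant forms by restricting them to genus $2$. The lower
bound for $\dim\Alg_\lambda$ is obtained in Section 5, and the upper bound in
Section 6.

We use Arthur's classification \cite{Arthur} for $\SO_5$, $\Sp_6$ and $\SO_8$,
and also through \cite{Taibi}; its status is discussed in the introduction of
\cite{CG}. Functionals on a representation of a real group are continuous
functionals on its smooth vectors. We write $[G]=G(\Q)\backslash G(\A)$, and fix
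a non-trivial character $\psi$ of $\Q\backslash\A$.

\section{Discrete series and the Howe correspondence}

Put $n_i=\lambda_i+5-i$. Until Section 6 we assume that $n_1+n_4=n_2+n_3$, and
we put
$$
(u,v,w)=(n_1+n_4,\ n_1-n_3,\ n_1-n_2)=\mu+(3,2,1).
$$
Then $v+w=n_1-n_4$ and $v-w=n_2-n_3$. Since $\lambda$ is regular, $n_4$, $w$ and
$v-w$ are at least $2$. We need five discrete series representations.
$$
\setlength{\extrarowheight}{2pt}
\begin{array}{|c|c|c|c|}\hline
 & \text{group} & \text{Harish-Chandra parameter} & \text{lowest $K$-type}\\ \hline
\pi_8 & \Sp_8(\R) & (n_1,n_4,-n_3,-n_2) & (n_1+1,n_4,-n_3-1,-n_2)\\
\Sigma_1 & \Or(4,4) & (n_1,n_4;n_2,n_3) & (n_1+1,n_4;n_2,n_3+1)\\
\Sigma_2 & \Or(4,4) & (u,0;v,w) & (u+1,0;v,w+1)\\
\pi_6 & \Sp_6(\R) & (u,-w,-v) & (u+1,-w-1,-v)\\
\Sigma_h & \Or(2,4) & (u;v,w) & (u+2;v-1,w)\\ \hline
\end{array}
$$
Write $\bar\pi$ for the complex conjugate of $\pi$, and $\Sigma'$ for the
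representation obtained from $\Sigma$ by changing the sign of the quadratic
form, which exchanges the two blocks. Let $\Theta(\pi)$ be the full theta lift
of $\pi$. It is zero or has a unique irreducible quotient \cite{Howe}, and this
quotient is the same in the smooth and algebraic settings \cite{BS}. We use the
following facts.
\begin{itemize}
\item[(a)] The pairs $(\pi_8,\Sigma_1)$, $(\pi_6,\Sigma_2)$ and
$(\pi_6,\Sigma_h)$ occur in the correspondence, and their lowest $K$-types
correspond in the joint harmonics \cite{Li,Paul}. This distinguishes $\Sigma_2$
from $\Sigma_2\otimes\det$. The same holds for the pairs $(\bar\pi,\Sigma')$.
\item[(b)] If a representation of $\Or(4,4)$ occurs with $\Sp_6(\R)$, its
infinitesimal character has an entry $0$. If it occurs with $\Sp_4(\R)$, it also
has an entry $\pm1$ \cite{Przebinda}.
\item[(c)] We have the following cases of the conservation relations \cite{SZ}.
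Over a local field, if $\Sigma$ and $\Sigma\otimes\det$ are representations of
$\Or_8$ occurring with $\Sp_{2m}$ and $\Sp_{2n}$, then $m+n\ge8$. A
representation of $\Sp_{2n}(\R)$ does not occur with two spaces of even
dimension at most $2n$ in different Witt towers. If a representation of
$\Sp_8(\Q_p)$ occurs with a split and a non-split even-dimensional space of
trivial discriminant, the sum of their dimensions is at least $20$.
\end{itemize}

\begin{lemma}\label{irred}
The full lift of $\pi_8$ to $\Or(4,4)$ is $\Sigma_1$, and the full lift of
$\Sigma_2$ to $\Sp_6(\R)$ is $\pi_6$.
\end{lemma}

\begin{proof}
It suffices to treat Harish-Chandra modules. Let $\pi$ be the representation to
be lifted and $\pi'$ its partner. Reorder the coordinates and change their signs
so that the Harish-Chandra parameters are non-negative and decreasing. The
lowest $K$-types of $\pi$ and $\pi'$ then both have coordinates
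$$
\tau=(n_1+1,n_2,n_3+1,n_4)\quad\text{or}\quad\tau=(u+1,v,w+1,0),
$$
where the fourth coordinate is omitted for $\Sp_6$. The non-compact positive
roots with coordinate sum $0$ are $e_1-e_j$ and $e_j-e_4$, for $j=2,3$. The
others have coordinate sum $2$.

The degree of a $K$-type, in the sense of Howe, is at least the sum of the
absolute values of its coordinates. Equality holds unless a weight of $\Or(4)$
has a zero entry, and a single zero entry adds at most $2$. Let $d=\sum\tau_i$.
The $K$-types of $\pi$ are obtained from $\tau$ by adding non-compact positive
roots. So they have degree at least $d$, and those $\kappa$ of degree $d$
satisfy $\kappa_1\ge\tau_1$ and $\kappa_4\le\tau_4$. By \cite[\S4]{Howe},
$\Theta(\pi)$ is generated by its $\tau$-isotypic part, it has no types of
degree less than $d$, and its types of degree $d$ correspond to types of $\pi$.
Hence they satisfy the same two inequalities.

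Now work with the identity component of the second group. Let $\pi'_0$ be its
discrete series with lowest $K$-type $\tau$, let $\fn$ be the sum of the
negative root spaces, and put $S=\dim(\fn\cap\fk)$. Frobenius reciprocity for
cohomological induction \cite[Theorem 5.120]{KV} gives
$$
\Hom_{\fg,K}\bigl(\pi'_0,\Theta(\pi)\bigr)\cong
H^S\bigl(\fn,\Theta(\pi)\bigr)_{\tau+2\rho_c}.
$$
Compute the right side by the Hochschild--Serre spectral sequence
$$
E_1^{p,q}=H^q\bigl(\fn\cap\fk,\Lambda^p(\fn\cap\fp)^*\otimes\Theta(\pi)\bigr).
$$
Each copy of $\tau$ gives a class of weight $\tau+2\rho_c$ in $E_1^{0,S}$. By
Kostant's theorem, a type $\kappa$ can contribute this weight to a column $p>0$
only if $\kappa+\rho_c$ is conjugate to $\nu+\rho_c$ under the Weyl group of
$K$, where $\tau-\nu$ is a sum of $p$ distinct non-compact positive roots.

Since $n_4,w,v-w\ge2$, the coordinates of $\nu$ are non-negative, and
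$\nu+\rho_c$ pairs non-negatively with every compact positive root except
perhaps $e_2-e_3$. Thus $\kappa=\nu$ or
$\kappa=(\nu_1,\nu_3-1,\nu_2+1,\nu_4)$. If one of the $p$ roots has coordinate
sum $2$, then $\kappa$ has degree less than $d$. (For $\Or(4,4)$, a zero entry
requires two such roots.) Otherwise $\kappa$ has degree $d$, and
$\kappa_1<\tau_1$ or $\kappa_4>\tau_4$. In neither case does $\kappa$ occur in
$\Theta(\pi)$.

All of these classes in $E_1^{0,S}$ therefore survive. So the $\tau$-isotypic
part of $\Theta(\pi)$ lies in a sum of copies of $\pi'_0$. It follows that
$\Theta(\pi)$ is semisimple, and hence irreducible.
\end{proof}

Let $V$ be a quadratic space of even dimension, and realize the Weil
representation of $\Sp_6\times\Or(V)$ on Schwartz functions of
$x=(x_1,x_2,x_3)\in V^3$. The unipotent radical $N$ of the Siegel parabolic
consists of symmetric matrices $n$, acting through multiplication by
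$\psi(\tr nQ(x))$, where $Q(x)$ is the Gram matrix. Let $m_{s,t}$ be the element
of the Levi factor which acts by the substitution
$$
(x_1,x_2,x_3)\longmapsto(x_1,x_2+sx_1,x_3+tx_1),
$$
and let $R$ be the group of products $nm_{s,t}$. For $ab\ne0$, define a
character of $R$ by
$$
\chi_{a,b}(nm_{s,t})=\psi(\tr nT_{a,b})\,\psi(s),\qquad
T_{a,b}=\operatorname{diag}(0,a,b).
$$
Suppose that $x^0=(e,y,z)$ has Gram matrix $T_{a,b}$ and $e\ne0$. Let
$U\cong e^\perp/e$ be the unipotent radical of the stabilizer of the line
through $e$, and let $\chi_y$ be its character $\psi((\,\cdot\,,y))$. Let $V_0$
be the orthogonal complement of $y$ and $z$ in $e^\perp/e$. The stabilizer of
$x^0$ is $S_0=V_0\rtimes\Or(V_0)\subset U\rtimes\Or(V_0)$.

The next lemma is a case of the results of Gomez and Zhu \cite{GZ}. In it we
ignore the differences between $\Sigma$ and its dual, which are isomorphic, and
between $\chi_y$ and $\chi_{-y}$, which are conjugate.

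\begin{lemma}\label{jacquet}
If $V$ is real and $\Sigma$ is an irreducible representation of $\Or(V)$, then
$$
\Hom_R\bigl(\Theta(\Sigma),\chi_{a,b}\bigr)\cong
\Hom_{U\rtimes\Or(V_0)}(\Sigma,\chi_y).
$$
The left side is zero if no $x^0$ exists.
\end{lemma}

\begin{proof}
An element of the left side is an equivariant tempered distribution on $V^3$
with values in the functionals on $\Sigma$. It is killed by the entries of
$Q(x)-T_{a,b}$. The vector field $D=x_1\cdot\partial/\partial x_2$ acts on it by
a non-zero scalar, and acts nilpotently on tempered distributions supported on
$x_1=0$. So the distribution is determined by its restriction to $x_1\ne0$.

On this open set, $Q$ is a submersion along $Q^{-1}(T_{a,b})$, and this fibre is
the single orbit $\Or(V)/S_0$. By Frobenius reciprocity the restriction is given
by an $S_0$-invariant functional on $\Sigma$. Since $m_{s,t}$ moves $x^0$ in the
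same way as an element of $U$, equivariance under $m_{s,t}$ becomes equivariance
under $U$.

Conversely, such a functional has moderate growth. So the integral over the
orbit converges on $D^k\Psi$ for $k$ large and every Schwartz function $\Psi$,
because $D^k\Psi$ vanishes to order $k$ along $x_1=0$. Dividing by the $k$th
power of the eigenvalue of $D$ gives an equivariant extension to $V^3$.
\end{proof}

\begin{lemma}\label{six}
The space $\Hom_R(\pi_6,\chi_{a,b})$ vanishes unless $a>0>b$, and has dimension
at most $v-w$. The same holds for $\bar\pi_6$ with $b>0>a$. Neither
representation has a non-zero functional transforming under $N$ by
$\psi(\tr nT)$ with $T$ definite.
\end{lemma}

\begin{proof}
By (a), $\pi_6$ is a quotient of $\Theta(\Sigma_h)$, so we apply
Lemma~\ref{jacquet} with $V=\R^{2,4}$. On $\SO_0(2,4)$, the representation
$\Sigma_h$ is the sum of two holomorphic and two antiholomorphic discrete
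series.

Since $\fg=\fu_\C\oplus\fk\oplus\fp^-$, a $\chi_y$-functional on a holomorphic
discrete series is determined by its restriction to the lowest $K$-type. There
it defines a constant vector times the holomorphic function $e^{2\pi i(y,\zeta)}$
on the tube domain. This has moderate growth only if $y$ lies in the closed
forward cone. The antiholomorphic series require the backward cone.

Hence $a>0$, so that $b<0$ and $V_0$ is a negative definite plane. Only two of
the four constituents can contribute, and a reflection of $V_0$ exchanges them.
The dimension is thus at most the number of $\SO(2)$-invariants in the
representation $(v-1,w)$ of $\SO(4)$. Its restriction to $\SO(3)$ has highest
weights $w,\dots,v-1$, so this number is $v-w$.

If $T$ is definite, the same application of Frobenius reciprocity produces a
functional on $\Sigma_h$ invariant under $\Or(2,1)$. It vanishes, because the
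rotation group of the positive plane has no invariants in $\Sigma_h$.
\end{proof}

\section{Triality and the archimedean period}

Let $G$ be the split group $\Spin_8$ over $\Z$, and let
$\rho_1,\rho_2,\rho_3:G\to\SO_8$ be its three representations of dimension $8$.
A maximal compact subgroup of $G(\R)$ is $\SU(2)^4/\{\pm1\}$, and the $\rho_i$
correspond to the three ways of dividing the four factors into two pairs.

\begin{lemma}\label{triality}
Of the four constituents of $\Sigma_1\circ\rho_1$, one, which we call $\sigma$,
is a constituent of $\Sigma_2\circ\rho_2$, and another is a constituent of
$\Sigma_2'\circ\rho_2$. The infinitesimal characters of the remaining two
relative to $\rho_2$, and that of $\sigma$ relative to $\rho_3$, have no zero
entry.
\end{lemma}

\begin{proof}
The weight $(p,q)$ of $\SO(4)$ is the weight $(p+q,p-q)$ of $\SU(2)^2$. The four
lowest $K$-types therefore consist of the pairs
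$$
(u+1,\ v+w+1)\quad\text{and}\quad(u+1,\ v-w-1),
$$
each taken in either order. In two cases $\rho_2$ pairs the entries $u+1$ with
each other, once in each block. This gives $(u+1,0;v,\pm(w+1))$ and
$(v,\pm(w+1);u+1,0)$. Any pairing which separates the entries $u+1$ reproduces
the two displayed pairs, and so the infinitesimal character
$(n_1,n_2,n_3,\pm n_4)$. The lemma follows, since a discrete series is
determined by its lowest $K$-type.
\end{proof}

Let $k$ be $\Q$ or $\R$. Define $U$, $\chi=\chi_y$ and $V_0$ as in Section 2,
using $\rho_2$ and numbers $a,b\in k$ with $ab<0$, and put $L=\Spin(V_0)$. We
call $(U,\chi,L)$ an \emph{admissible triple}. The space $V_0$ has signature
$(2,2)$. It is isotropic over $k$, being a hyperplane in a split space of
dimension $5$.

Relative to $\rho_1$, the group $U$ is the unipotent radical of the stabilizer
of a maximal isotropic subspace. Its characters are the alternating forms on
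$k^4$, and the quadratic form on them is a multiple of the Pfaffian. Thus $\chi$
is a symplectic form, the subgroup $\Spin_5$ fixing $\chi$ is its symplectic
group, and $L\subset\Sp_4$ is $\SL_2(F)$ with $F=k[t]/(t^2+ab)$.

For the rest of this section, $H$ denotes the subgroup
$\Sp_4(\R)\times\SL_2(\R)^2$ of $\Sp_8(\R)$.

\begin{proposition}\label{bound}
$\dim\Hom_H(\pi_8,\C)\le v-w$.
\end{proposition}

\begin{proof}
We may replace $\pi_8$ by its dual $\bar\pi_8$. Realize the Weil representation
of $\Sp_8\times\Or_8$ on Schwartz functions on $W_\R^4$. The group $U$ acts
through the symplectic Gram matrix. Let $x^0$ be a basis of $W''_\R$ with Gram
matrix $\chi$, chosen so that $L$ corresponds to $\SL_2(\R)^2\subset H$. Its
orbit $\Sp(W'_\R)\backslash\Sp_8(\R)$ is closed. Given an $H$-invariant
functional $\eta$ on $\bar\pi_8$, the integral
$$
\Psi\otimes f\longmapsto\int_{\Sp(W'_\R)\backslash\Sp_8(\R)}
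\Psi(g^{-1}x^0)\,\eta(gf)\,dg
$$
converges, is invariant under $\Sp_8(\R)$, and transforms under $U\rtimes L$ by
$\chi$. It is non-zero if $\eta$ is. By Lemma~\ref{irred}, we obtain an
injection
$$
\Hom_H(\bar\pi_8,\C)\longrightarrow\Hom_{U\rtimes L}(\Sigma_1\circ\rho_1,\chi).
$$

Let $\sigma_0$ be a constituent of $\Sigma_1\circ\rho_1$, and regard it as a
representation of $\SO_0(4,4)$ through $\rho_2$. The inclusion
$\Or(V_0)\subset\Or(4,4)$ is bijective on components, and $L$ covers
$\SO_0(V_0)$. By Lemma~\ref{jacquet},
$$
\Hom_{U\rtimes L}(\sigma_0,\chi)\cong
\Hom_{U\rtimes\Or(V_0)}(\Ind\sigma_0,\chi)\cong
\Hom_R\bigl(\Theta(\Ind\sigma_0),\chi_{a,b}\bigr).
$$
Now $\Ind\sigma=\Sigma_2\oplus(\Sigma_2\otimes\det)$, and the second summand has
zero lift by (c). By (b) and Lemmas \ref{irred} and \ref{triality}, the four
representations $\Theta(\Ind\sigma_0)$ are $\pi_6$, $\bar\pi_6$, $0$ and $0$. By
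Lemma~\ref{six}, at most one of them contributes, and it contributes at most
$v-w$.
\end{proof}

Choose a Cartan decomposition $\fg=\fk\oplus\fp$ for $\Sp_8(\R)$ compatible with
$H$, and a generator $X_H$ of the line $\Lambda^{10}\fp_H$. The space
$$
H^{10}(\fg,K;\pi_8\otimes V_\lambda)=
\Hom_K(\Lambda^{10}\fp\otimes V_\lambda,\pi_8)
$$
is a line; let $\omega$ be a generator.

We recall some facts which hold for any regular $\lambda$ \cite{BW,VZ}. The only
unitary representations with cohomology in $V_\lambda$ are the sixteen discrete
series with parameters $(\pm n_1,\dots,\pm n_4)$, and their cohomology lies in
degree $10$. It has Hodge type $(p,p)$ exactly when the entries of the parameter
sum to zero. In the present case this singles out $\pi_8$ and $\bar\pi_8$.

\begin{proposition}\label{test}
The map
$$
\gamma:\Hom_H(\pi_8,\C)\longrightarrow(V_\lambda^H)^*,\qquad
\gamma(\eta)(\xi)=\eta\bigl(\omega(X_H\otimes\xi)\bigr),
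$$
is bijective.
\end{proposition}

\begin{proof}
By Proposition~\ref{bound}, it suffices to show that $\dim V_\lambda^H\ge v-w$
and that $\gamma$ is onto.

The spaces of $H$-invariants in $\Lambda^2W$ and $\Lambda^4W$ have dimensions
$3$ and $4$. So $V_{1100}^H$ and $V_{1111}^H$ have dimensions $2$ and $1$. Since
$\Lambda^2V_{1100}=V_{2110}\oplus V_{2000}$ and $V_{2000}^H=0$, we also have
$V_{2110}^H\ne0$. Now
$$
\lambda=(\lambda_2-\lambda_3)(1,1,0,0)+(\lambda_1-\lambda_2)(2,1,1,0)
+\lambda_4(1,1,1,1),
$$
and the Cartan product makes $\bigoplus_\nu V_\nu$ an integral domain. Products
of the invariants just found give $\lambda_2-\lambda_3+1=v-w$ independent
elements of $V_\lambda^H$.

For surjectivity we use compact geodesic cycles, in the manner of \cite{MR,TW}.
Take a quaternion algebra over a real quadratic field which is split at exactly
one real place, and the unitary group of the hermitian form
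$\sum_{i=1}^4x_i\bar x_i$. A suitable congruence subgroup gives a compact
quotient $X$ of the Siegel space in which $H$ defines an embedded compact
submanifold $Z$ \cite{MR}.

The conormal bundle of $Z$ is
$E\otimes L_1\oplus E\otimes L_2\oplus L_1\otimes L_2$, where $E$, $L_1$ and
$L_2$ are the Hodge bundles of the three factors. On the compact dual of $Z$,
its top Chern class is $2c_1(E)c_2(E)c_1(L_1)c_1(L_2)$, which is non-zero. By
Hirzebruch proportionality, $Z\cdot Z\ne0$. For $\xi,\xi'\in V_\lambda^H$ we
have
$$
\int_Z\bigl\langle[Z,\xi'],\xi\bigr\rangle=(Z\cdot Z)\,\langle\xi',\xi\rangle ,
$$
and the invariant pairing is non-degenerate on $V_\lambda^H$. So every linear
form on $V_\lambda^H$ is obtained by integrating a class of type $(p,p)$ over
$Z$.

By Matsushima's formula, such a class comes from copies of $\pi_8$ and
$\bar\pi_8$, on which integration over the orbit of $H$ is an invariant
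functional. Thus $(V_\lambda^H)^*$ is the sum of the images of $\gamma$ and of
its analogue for $\bar\pi_8$. These images coincide. Indeed, a similitude of
factor $-1$ which normalizes $K$ and preserves the three symplectic summands
exchanges $\pi_8$ with $\bar\pi_8$. It is a scalar multiple of an element of
$H(\C)$, so it acts on $V_\lambda^H$ by a scalar.
\end{proof}

\section{The Fourier coefficients of a cusp form of genus $3$}

The hypothesis of level one is essential in this section.

\begin{lemma}\label{two}
Let $\Pi$ be an everywhere unramified cuspidal representation of $\PGSp_4(\A)$
which is not globally generic, and let $B$ be a non-degenerate indefinite binary
form. The $B$th Fourier coefficient of any form in $\Pi$, along the Siegel
parabolic, is left invariant under $\SO_0(B,\R)$.
\end{lemma}

\begin{proof}
We use the classification of \cite{Arthur}, which is made explicit in
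\cite{Schmidt}. Parameters of Soudry and Howe--Piatetski-Shapiro type involve a
non-trivial quadratic character, so they do not occur in level one.

If $\Pi$ is of Saito--Kurokawa type, it is a theta lift from
$\widetilde{\SL}_2$. Its $B$th coefficient is then invariant under $\SO(B,\A)$
\cite{PS,Gan}.

Otherwise the parameter is generic, and its packet has a globally generic member
\cite{GRS}. The unramified local packets are singletons. By multiplicity one,
$\Pi_\infty$ is a non-generic member of its packet, and hence a holomorphic
discrete series or a limit of such. The $B$th coefficient then vanishes by
Koecher's principle.
\end{proof}

\begin{proposition}\label{coefficient}
Let $\varphi$ be a non-zero cusp form on $\Sp_6(\Z)\backslash\Sp_6(\R)$ which
generates $\pi_6$. There are $a,b\in\Q$ with $ab<0$, and $g\in\Sp_6(\A)$, such
that
$$
\int_{[R]}\varphi(rg)\,\chi_{a,b}^{-1}(r)\,dr\ne0 .
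$$
\end{proposition}

\begin{proof}
Label the roots of the split torus so that $N$ has roots $e_i+e_j$, and so that
$s$ and $t$ belong to $e_1-e_2$ and $e_1-e_3$. We first show that the constant
term of $\varphi$ along the root group of $2e_1$ is non-zero.

Suppose that it vanishes, and let $\varphi=\sum_Ta_T$ be the expansion along
$N$, indexed by half-integral matrices. Then $a_T=0$ when $T_{11}=0$, and so, by
$\GL_3(\Z)$-invariance, whenever $T$ is isotropic over $\Q$. By Lemma~\ref{six},
$a_T=0$ when $T$ is definite. Hence $a_{T_0}\ne0$ for some non-degenerate
indefinite $T_0$. After a change of basis of $\Z^3$, we have
$$
T_0=\begin{pmatrix}B&r\\ {}^tr&c\end{pmatrix}
$$
with $B$ indefinite and $r\ne0$.

For $g\in\Sp_6(\R)$, consider the function $h\mapsto\varphi(hg)$ on
$\Sp_4(\Z)\backslash\Sp_4(\R)$. It is bounded, as are all its derivatives, and
its constant term along $2e_1$ vanishes. This root group lies in the unipotent
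radicals of both standard maximal parabolics. So the function is cuspidal, and
no component of its spectral expansion is globally generic. By Lemma~\ref{two},
$$
\sum_Ta_T(mg)=\sum_Ta_T(g),\qquad m\in\SO_0(B,\R),
$$
where $T$ runs over the matrices with upper left block $B$. Replace $g$ by $ng$
with $n\in N(\R)$, and compare characters of $N(\R)$. We find that the orbit of
$T_0$ under the connected group $\SO_0(B,\R)$ consists of half-integral
matrices. It is therefore a point, so $r=0$, which is a contradiction.

Next we make successive Fourier expansions. The group $\Sp_4(\Q)$ is transitive
on the non-trivial characters of the unipotent group with roots $2e_1$ and
$e_1\pm e_j$. As $\varphi$ is cuspidal, its coefficient $\varphi_1$ for the
character $\psi(s)$ is non-zero. It is left invariant under the rational points
of the Jacobi group with roots $2e_2$, $e_2\pm e_3$ and $\pm2e_3$.

If the constant term of $\varphi_1$ along $2e_2$ were non-zero, we could expand
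it along $e_2\pm e_3$ and then along $2e_3$. Cuspidality would yield a non-zero
Whittaker coefficient. This is impossible: the chamber of $\pi_6$ has a compact
simple root, so $\pi_6$ is not generic.

Thus $\varphi_1$ has a non-zero coefficient of some index $a\ne0$ along $2e_2$.
The components of its theta decomposition are genuine automorphic functions on
$\widetilde{\SL}_2(\A)$. A non-zero genuine function cannot equal its constant
term, since it would then be invariant under the whole group. So one of them has
a non-zero coefficient of some index $b\ne0$. This gives a non-zero
$\chi_{a,b}$-coefficient of $\varphi$, and $ab<0$ by Lemma~\ref{six}.
\end{proof}

\section{The periods of a cusp form of genus $4$}

Each $\rho_i$ identifies $G(\Z)\backslash G(\R)$ with
$[\Or_8]/\Or_8(\hat\Z)$, where $\Or_8$ is the orthogonal group of the even
unimodular lattice of signature $(4,4)$. The same space is also
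$[\PGSO_8]/\PGSO_8(\hat\Z)$.

Let $M_8$, $M$ and $M_6$ be the spaces of homomorphisms from $\pi_8$, $\sigma$
and $\pi_6$ to the cusp forms for $\Sp_8(\Z)$, $G(\Z)$ and $\Sp_6(\Z)$. Since
$\mu$ is regular and $u>v+w$, the dimension of $M_6$ is the Hodge number
$h^{u,v+w}$ in Theorem~\ref{main}.

Theta lifting with unramified data, using first $\rho_1$ and then $\rho_2$,
gives linear maps
$$
M_8\xrightarrow{\ \beta\ }M\xrightarrow{\ \alpha\ }M_6 .
$$
Their adjoints are the lifts in the opposite directions. All four lifts are
cuspidal by the tower property \cite{Rallis}. Indeed, by (b) and (c), neither
$\pi_8$ nor $\pi_6$ occurs with $\Or(3,3)$, while $\Sigma_1$ does not occur with
$\Sp_6(\R)$, nor $\Sigma_2$ with $\Sp_4(\R)$.

\begin{lemma}\label{onto}
The maps $\alpha$ and $\beta$ are surjective.
\end{lemma}

\begin{proof}
We show that the adjoints are injective. Their kernels are stable under Hecke
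operators, so it suffices to treat eigenforms.

Consider a cuspidal representation of $\Sp_6(\A)$, respectively $\Or_8(\A)$,
whose lifts to the smaller groups of the tower vanish. By the boundary case of
the Rallis inner product formula \cite{GQT}, its lift to $\Or_8$, respectively
$\Sp_8$, is non-zero provided that all local lifts are non-zero and the standard
$L$-function does not vanish at $s=1$.

The local condition holds for unramified representations, and at the real place
by (a). No two of the numbers $0,\pm u,\pm v,\pm w$ differ by $1$, and neither
do two of the numbers $\pm n_i$. So the Arthur parameter is generic, and the
$L$-function is a product of $L$-functions of unitary cuspidal representations
of general linear groups \cite{Arthur}. These do not vanish at $s=1$ \cite{JS}.
\end{proof}

\begin{proposition}\label{period}
Let $\Phi\in M_8$, and suppose that $\alpha\beta(\Phi)\ne0$. Then some form in
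the image of $\Phi$ has non-zero integral over $[H]$, for some special subgroup
$H$.
\end{proposition}

\begin{proof}
By Proposition~\ref{coefficient}, there are a form $f$ in the image of
$\beta(\Phi)$ and an adelic Schwartz function $\Psi$ such that the theta lift of
$f$ to $\Sp_6$ has a non-zero $\chi_{a,b}$-coefficient, with $ab<0$. This
coefficient is
$$
\int_{[\Or_8]}f(h)\int_{(\Q\backslash\A)^2}\ \sum_{Q(x)=T_{a,b}}
(m_{s,t}\Psi)(h^{-1}x)\,\psi(-s)\,ds\,dt\,dh .
$$
The integral over $s$ kills the terms with $x_1=0$. The other terms form the
orbit of $x^0$, and the integral unfolds to
$$
\int_{S_0(\A)\backslash\Or_8(\A)}\Psi(h^{-1}x^0)
\int_{[U\rtimes\Or(V_0)]}f(h'h)\,\chi_y(h')\,dh'\,dh .
$$
Hence a translate of $f$ has a non-zero period over $[U\rtimes L]$. We have
$\Or_8(\A)=\Or_8(\Q)\SO_0(4,4)\Or_8(\hat\Z)$. After a rational conjugation and a
real translation of $f$, we obtain an admissible triple over $\Q$ with
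$$
\int_{[U\rtimes L]}f(h)\,\chi(h)\,dh\ne0 .
$$

Now view $f$ through $\rho_1$. It is a limit of sums of theta lifts of forms
$\phi$ in the image of $\Phi$, so one such lift has a non-zero period. Compute
it in the model on $W^4$. The rational points of $W^4$ with Gram matrix $\chi$
form a single $\Sp_8(\Q)$-orbit. Let $x^0$ be one of them, let $W''$ be its
span, and let $W'$ be the orthogonal complement. Through $x^0$, the group $L$
acts on $W''$, and $H=\Sp(W')\times L$ is special. The period unfolds to
$$
\int_{\Sp(W')(\A)\backslash\Sp_8(\A)}\Psi'(g^{-1}x^0)\int_{[H]}\phi(hg)\,dh\,dg
$$
for a Schwartz function $\Psi'$. This converges absolutely, since $\phi$ is
bounded and the orbit is closed. So the inner integral is non-zero for some $g$.
By strong approximation, we may take $g$ real after replacing $H$ by a rational
conjugate.
\end{proof}

\begin{corollary}\label{lower}
The classes $[Z_H,\xi]$ span a space of dimension at least $\dim M_6$.
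\end{corollary}

\begin{proof}
For $\Phi\in M_8$, the closed form $\Phi\circ\omega$ is rapidly decreasing, and
so defines a compactly supported class \cite{Borel}. Its pairing with
$[Z_H,\xi]$ is its integral over $Z_H$ against $\xi$. Conjugate $H(\R)$ to the
subgroup of Section 3. The integral then becomes a non-zero constant times
$\gamma(\eta)(\xi)$, where $\eta$ is the functional on $\pi_8$ given by the
period over $[H]$.

By Propositions \ref{test} and \ref{period}, an element $\Phi$ which pairs to
zero with every $[Z_H,\xi]$ lies in the kernel of $\alpha\beta$. By
Lemma~\ref{onto}, this kernel has codimension $\dim M_6$.
\end{proof}

\section{The calculation of $\Alg_\lambda$}

Now let $\lambda$ be any regular weight. We may assume that $|\lambda|$ is even,
since otherwise the cohomology vanishes.

An algebraic class lies in the part of lowest weight of
$H^*(\CA_4,\VV_\lambda)$. This part is the image of the intersection cohomology
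of the Satake compactification, and hence of $L^2$-cohomology
\cite{Looijenga}. Only discrete series contribute, and they occur only
cuspidally \cite{Wallach}. Thus the part of lowest weight is
$H^{10}_!(\CA_4,\VV_\lambda)$, and it equals the cuspidal cohomology.

We make a Tate twist so that it has weight $0$. Its part of type $(0,0)$
vanishes except in two cases:
\begin{enumerate}
\item[(A)] $n_1+n_4=n_2+n_3$, when it comes from $\pi_8$ and $\bar\pi_8$;
\item[(B)] $n_1=n_2+n_3+n_4$, when it comes from the discrete series with
parameter $(n_1,-n_4,-n_3,-n_2)$ and its conjugate.
\end{enumerate}
Complex conjugation on $\CA_4(\C)$ commutes with the Hecke operators of
$\PGSp_8$, and exchanges the contributions of the two discrete series.

Say that a Hecke eigenspace is \emph{of Tate type} if, for every $\ell$ and
every isomorphism $\iota:\C\cong\bar\Q_\ell$, its realization has a non-zero
vector fixed by an open subgroup of the Galois group. By the Hodge--Tate
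decomposition, such an eigenspace has a non-zero part of type $(0,0)$.

We use the following results.
\begin{itemize}
\item[(d)] For each eigenspace and each $\iota$, there is a semisimple
$\Spin_9(\bar\Q_\ell)$-valued Galois representation $r$, unramified outside
$\ell$ and crystalline at $\ell$, whose Frobenius classes are the Satake
parameters. Every constituent of the realization of the eigenspace occurs in
$\mathrm{spin}\circ r$ \cite{Taibi}.
\item[(e)] A pure, regular, totally odd, polarizable weakly compatible system
over $\Q$ is a sum of systems which are potentially cuspidal automorphic
\cite{PT}. If it has weight $0$, then by Brauer induction and \cite{JS}, its
$L$-function is meromorphic and has no zero at $s=1$.
\item[(f)] If the standard $L$-function of a cuspidal representation of
$\Sp_8(\A)$ has a pole at $s=1$, the representation has a non-zero lift to
$\Or(V)$, for some $V$ of dimension $8$ and trivial discriminant \cite{KR}. If
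the same holds for a cuspidal representation of $\Or_8(\A)$, then its twist by
some automorphic sign character has a non-zero lift to $\Sp_6$ \cite{GJS}.
\end{itemize}

\begin{proposition}\label{upper}
Eigenspaces of Tate type occur only in case \textup{(A)}. In that case,
$\alpha\beta$ is injective on the sum $M_8^{\mathrm{T}}$ of the corresponding
eigenspaces of $M_8$.
\end{proposition}

\begin{proof}
Let $\Phi$ be an eigenform contributing to the part of type $(0,0)$ of an
eigenspace of Tate type. In case (A), take $\Phi\in M_8$. The vectors with
finite orbit in $\mathrm{spin}\circ r$ form a representation with finite image
which is crystalline at $\ell$ and unramified elsewhere. It is unramified
everywhere, and hence trivial.

The invariants of a semisimple orthogonal representation form a non-degenerate
subspace, so $r$ fixes an anisotropic spinor. Its stabilizer is the subgroup
$\Spin_7$ of $\Spin_9$ under which the standard and spin representations
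decompose as $1+8$ and $1+7+8$. Hence
$$
\mathrm{std}\circ r=1\oplus r_8,\qquad
\mathrm{spin}\circ r=1\oplus r_7\oplus r_8 .
$$
This holds for every $\iota$, so $r_7$ and $r_8$ form weakly compatible systems.
They are orthogonal, hence totally odd and polarizable, and they are pure of
weight $0$ \cite{Clozel}.

The Hodge--Tate weights of $r_8$ are the distinct numbers $\pm n_i$. By (e),
$L(s,\Phi,\mathrm{std})=\zeta(s)L(s,r_8)$ has a pole at $s=1$, and so $\Phi$
lifts to a group $\Or(V)$ as in (f). An unramified representation of
$\Sp_8(\Q_p)$ occurs with the split space of dimension $10$. By (c), $V$ is then
split at every prime, and so it is either split or definite. In case (B), the
real component of $\Phi$ occurs with $\Or(2,6)$ or $\Or(6,2)$ \cite{Paul}, which
contradicts (c). So we are in case (A), $V$ is split, and $\beta(\Phi)\ne0$. The
argument applies to any eigenvector in $M_8^{\mathrm{T}}$ for the Hecke algebra
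of $\Sp_8$, so $\beta$ is injective on $M_8^{\mathrm{T}}$.

The Hodge--Tate weights of $r_7$ are now $0,\pm u,\pm v,\pm w$. By (e) again,
$L(s,\Phi,\mathrm{spin})$ has a pole at $s=1$. Let $f$ be a component of
$\beta(\Phi)$ which is an eigenvector for the Hecke algebra of $\PGSO_8$, and
let $L_i(s,f)$ be its standard $L$-function relative to $\rho_i$. On Satake
parameters, the theta correspondence for similitudes is given by the inclusion
$\Spin_8\subset\Spin_9$ (see \cite{CG}). Thus, up to finitely many Euler
factors,
$$
L(s,\Phi,\mathrm{spin})=L_2(s,f)\,L_3(s,f),
$$
and $L_i(s,f)$ has a pole for $i=2$ or $i=3$.

Apply (f) to the constituents of the representation of $\Or_8(\A)$ generated by
$f$ through this $\rho_i$. An unramified representation of $\Or_8(\Q_p)$ occurs
with $\Sp_8$, so by (c) the sign character is trivial at every prime, and hence
trivial. Each constituent therefore has a non-zero lift to $\Sp_6$. By (b) and
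Lemma~\ref{triality}, $i=2$.

So $\beta(M_8^{\mathrm{T}})$ lies in the span of the eigenvectors for which
$L_2(s,f)$ has a pole. The kernel of $\alpha$ is stable under the Hecke algebra
of $\Or_8$ relative to $\rho_2$, and the last paragraph shows that it contains
no eigenvector with such a pole. Thus $\alpha$ is injective on this span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The space $\Alg_\lambda\otimes\C$ is stable under Hecke operators, and every
eigenspace which it meets is of Tate type. Part (1) follows from
Proposition~\ref{upper}.

In case (A), the Galois group acts on $\Alg_\lambda$ through a finite quotient,
and hence trivially, as in the preceding proof. In particular, $\Alg_\lambda$ is
fixed by complex conjugation. It lies in the part of type $(0,0)$, so projection
to the contribution of $\pi_8$ embeds $\Alg_\lambda\otimes\C$ in
$M_8^{\mathrm{T}}$. By Corollary~\ref{lower} and Proposition~\ref{upper},
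$$
\dim M_6\ \le\ \dim\operatorname{span}\bigl\{[Z_H,\xi]\bigr\}\ \le\
\dim\Alg_\lambda\ \le\ \dim M_8^{\mathrm{T}}\ \le\ \dim M_6 .
$$
All of these are equalities, which proves (2). Moreover,
$\Alg_\lambda\otimes\C\cong M_8^{\mathrm{T}}$ as Hecke modules, which proves
(3).
\end{proof}

\end{document}
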